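\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide,esint,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sf}{\mathbb{S}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\BX}{\mathbf{B}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Alex}{Alex}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Lip}{Lip}

\title[Energy minimizing maps into Alexandrov spaces]{Partial regularity and rectifiability for energy minimizing maps into Alexandrov spaces}
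\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider energy minimizing maps from a domain of $\R^m$ into a compact, finite dimensional Alexandrov space with curvature bounded below. We prove that they are H\"older continuous outside a closed $(m-3)$-rectifiable set with locally finite Minkowski content. The estimates depend on the target only through its dimension and lower bounds on its curvature and on the volume of unit balls. For targets which are merely Lipschitz manifolds, we show that a pointwise version of the codimension three estimate survives, but that partial regularity is false: the singular set can have positive Lebesgue measure.
\end{abstract}

\maketitle

\section{Introduction}

The regularity theory of energy minimizing maps in higher dimensions goes back to Schoen and Uhlenbeck \cite{SU}, who proved that a minimizer with values in a smooth compact manifold is smooth outside a closed set of codimension three. Naber and Valtorta \cite{NV17} later showed that this set is rectifiable and obeys uniform Minkowski bounds.

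Many natural targets are not smooth. Under an \emph{upper} curvature bound there is an extensive theory, initiated in \cite{GS,KS} and based on the convexity of the distance; see \cite{Dees,SS} for rectifiability results in that setting. Less is known when the singularities of the target carry positive curvature. Two-dimensional domains are treated in great generality in \cite{LW16}. In higher dimensions there are Luckhaus' blow-up method \cite{Luc} and results for targets with an explicit local structure: round cones \cite{HL93}, polyhedra and piecewise uniformly regular Lipschitz manifolds \cite{Wang}, and spaces of unordered $Q$-tuples \cite{Alm,Hir}. The result closest to ours belongs to the last group. It is due to Hirsch, Stuvard and Valtorta, and builds on the work of Hirsch.

\begin{theorem}[\cite{Hir,HSV}]\label{th_HSV}
Let $\mathcal N$ be a smooth closed Riemannian manifold, and let $u\colon B_2\subset\R^m\to\mathcal A_Q(\mathcal N)$ be a minimizing $Q$-valued map with energy at most $\Lambda$. Then $u$ is locally H\"older continuous outside a closed $(m-3)$-rectifiable set $\Sigma$, and $\Vol(B_r(\Sigma\cap B_1))\le C(m,\mathcal N,Q,\Lambda)r^3$.
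\end{theorem}

Being a quotient of $\mathcal N^Q$ by isometries, $\mathcal A_Q(\mathcal N)$ is an Alexandrov space with curvature bounded \emph{below}. So are all compact Riemannian orbifolds, all boundaries of convex bodies, and all Gromov--Hausdorff limits of $n$-manifolds with a common lower bound on sectional curvature. The singular points of such a space may be dense. Partial regularity is known when the \emph{domain} is an Alexandrov space and the target is smooth \cite{GJZ}. For general Alexandrov \emph{targets} and $m\ge3$ the problem has, to our knowledge, remained open. Our first goal is to solve it.

For $n\geq2$ and $v>0$, let $\Alex(n,v)$ be the class of complete $n$-dimensional Alexandrov spaces of curvature $\ge-1$, with or without boundary, in which every unit ball has $\Ha^n$-measure at least $v$. After scaling, every compact $n$-dimensional Alexandrov space belongs to such a class. We denote by $\sing(u)$ the relatively closed set of points having no neighborhood on which $u$ is continuous.

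\begin{theorem}\label{th_alex}
Let $m\ge3$ and $X\in\Alex(n,v)$, and let $u\colon B_2\subset\R^m\to X$ be energy minimizing with energy at most $\Lambda$. Then $u$ is locally $C^{0,\alpha}$ outside $\sing(u)$, with $\alpha=\alpha(m,n,v)>0$. The set $\sing(u)$ is countably $(m-3)$-rectifiable, and
\begin{equation}\label{eq_mink}
\Vol\big(B_r(\sing(u)\cap B_1)\big)\le C(m,n,v,\Lambda)\,r^3\qquad\text{for }0<r\le1 .
\end{equation}
\end{theorem}

The codimension is optimal because of the map $x/|x|$ from $\R^3$ to $\Sf^2$. The exponent $\alpha$ has to depend on $v$, as shown by the minimizer $z\mapsto z^{1/Q}$ into the cone $\mathbb C/\mathbb Z_Q$. Even for smooth targets the statement goes beyond \cite{SU,NV17}, since no upper curvature bound and no injectivity radius enter the constants. In Section \ref{sec_last} we also show that $\sing(u)$ is empty if $X$ has non-negative curvature and Euclidean volume growth.

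The usual proofs of such results argue by compactness and compare $u$ with symmetric model maps. In our setting this would call for a theory of limits of minimizers into varying singular spaces. We avoid it by means of the main idea of \cite{HSV}, which is to measure symmetry by the \emph{energy of $u$ along a subspace}. This quantity involves only the pull-back metric, and it is controlled by domain variations alone. We prove a linear inequality, Proposition \ref{prop_key}, which bounds the full energy by the energy along any $(m-2)$-plane plus the pinching of the monotone quantity. It takes the place of all the compactness arguments in the Naber--Valtorta scheme. The geometry of $X$ enters through a quantitative version of Perelman's strictly concave functions \cite{Per,Kap}. Their gradient flows give both the comparison maps and a substitute for the Euler--Lagrange equation.

A large part of the argument uses only that small balls of $X$ admit Lipschitz contractions. This allows us to decide also what happens for general Lipschitz targets, without the piecewise regularity assumed in \cite{Wang}.

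\begin{theorem}\label{th_lip}
\begin{itemize}
\item[$(i)$] Let $X\subset\R^N$ be a compact Lipschitz neighborhood retract, and let $u\colon\Omega\subset\R^m\to X$ be energy minimizing, $m\geq 3$. The set of points $x$ where $r^{2-m}\int_{B_r(x)}|Du|^2$ does not tend to $0$ with $r$ is countably $(m-3)$-rectifiable. For every $x$ outside a set of Hausdorff dimension at most $m-3$, there are $p\in X$ and $\alpha>0$ such that $\fint_{B_r(x)}|u-p|^2=O(r^\alpha)$ as $r\to0$.
\item[$(ii)$] For every $\eta>0$ there are a bi-Lipschitz image $X$ of $\Sf^3$ in some $\R^N$ and an energy minimizing map $u\colon B_1\subset\R^3\to X$ with $\Vol(B_1\setminus\sing(u))<\eta$.
\end{itemize}
\end{theorem}

The target in $(ii)$ is a Lipschitz neighborhood retract. Adding dummy variables, one sees that partial regularity fails for it in every dimension $m\ge3$.

The paper is organized as follows. After recalling the background and the monotonicity formula, we state the main estimate on the sets where the energy is not small, and prove the linear inequality mentioned above. Next comes the $\e$-regularity theorem for Alexandrov targets. We then quote the Reifenberg theorems, estimate the Jones numbers and carry out the covering argument. The last section contains the case of non-negative curvature and the counterexample.

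\section{Notation and preliminaries}

Throughout, $m\ge3$, $k:=m-3$, $\Omega\subset\R^m$ is open, and $(X,d)$ is a complete separable metric space. Open balls are denoted by $B_r(x)$ in $\R^m$ and by $\BX_r(p)$ in $X$, and $B_r(S)$ is the $r$-neighborhood of a set $S$.

\subsection{Energy minimizing maps into metric spaces}
We refer to \cite{KS,HKST,LW17} for the following facts. A measurable map $u\colon\Omega\to X$ belongs to $W^{1,2}(\Omega,X)$ if the functions $d(u,p)$, $p\in X$, are in $W^{1,2}(\Omega)$ and their gradients have a common bound in $L^2$. By Lipschitz approximation and Kirchheim's theorem \cite{Kir}, at a.e.\ $x$ there is a seminorm $e\mapsto|D_eu|(x)$ such that
\begin{equation}\label{eq_md}
d(u(y),u(z))=|D_{y-z}u|(x)+o(|y-x|+|z-x|)
\end{equation}
as $y,z\to x$ within a set of density one at $x$. For Lipschitz $f\colon X\to\R$ one has $|D_e(f\circ u)|\le\Lip(f)|D_eu|$.

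We say that $X$ has \emph{Euclidean differentials} if, for all such $u$ and a.e.\ $x$, we have $|D_eu|^2=\pi(e,e)$ for a non-negative symmetric bilinear form $\pi=\pi_u(x)$. This is property (ET) of \cite{LW17}. It holds for subsets of $\R^N$, and also for Alexandrov spaces. Indeed, by \eqref{eq_md} the seminorm inherits the four point comparison with curvature $0$. Hence it satisfies one of the parallelogram inequalities, and therefore the parallelogram identity.

We write $|Du|^2$ for the trace of $\pi$, and $|D_Vu|^2$ for its trace on a subspace $V$, or on the linear part of $V$ if $V$ is affine. Up to a dimensional factor, $\int|Du|^2$ is the Korevaar--Schoen energy. The map $u$ is \emph{energy minimizing} if its energy does not exceed that of any map agreeing with $u$ outside a compact subset of $\Omega$. We will use the Sobolev--Poincar\'e inequality
\begin{equation}\label{eq_poinc}
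\inf_{p\in X}\fint_{B_r(x)}d(u,p)^2\le C(m)\,r^2\Big(\fint_{B_r(x)}|Du|^{q}\Big)^{2/q},\qquad q=\frac{2m}{m+2}.
\end{equation}

If $f$ is a diffeomorphism of the domain, then $\pi_{u\circ f}=f^*\pi_u$. The usual computation therefore shows that minimizers satisfy the inner variation formula
\begin{equation}\label{eq_inner}
\int\sum_{i,j}\big(|Du|^2\delta_{ij}-2\pi_{ij}\big)D_iY^j=0
\end{equation}
for smooth, and by approximation for Lipschitz, compactly supported vector fields $Y$.

\begin{definition}\label{def_adm}
The space $X$ is \emph{$(A,s_0)$-admissible} if it has Euclidean differentials and, for all $p\in X$ and $0<s\le s_0$, there is $H\colon\BX_s(p)\times[0,1]\to X$ such that $H(\cdot,0)$ is the inclusion, $H(\cdot,1)$ is constant, and
\[
d(H(y,t),H(y',t'))\le A\big(d(y,y')+s|t-t'|\big).
\]
\end{definition}

A compact Lipschitz neighborhood retract in $\R^N$ is admissible, since one can compose $(1-t)y+tp$ with the retraction.

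\subsection{Alexandrov spaces}
Let $X\in\Alex(n,v)$ and $0<R\le1$. Geodesics are always minimizing and have unit speed. We need the following standard facts from \cite{BGP,Pet,AKP}, in which $c$ and $C$ depend only on $n$.

\begin{itemize}
\item[(F1)] By the Bishop and Bishop--Gromov inequalities, $cv\le R^{-n}\Ha^n(\BX_R(p))\le C$.
\item[(F2)] For each $z\in\BX_R(p)$ choose a geodesic from $p$ to $z$, and let $z_t$ be its point at distance $t\,d(p,z)$ from $p$, where $0<t<1$. By triangle comparison, $t\,d(z,z')\le(1+CR^2)\,d(z_t,z'_t)$.
\item[(F3)] Let $\gamma$ be a geodesic staying at distance at least $R/8$ from $z$, and let $f(t)=d(\gamma(t),z)$. Then $f''\le C/R$ in the sense of distributions. The right derivative of $f$ is $-\cos\vartheta$, where $\vartheta$ is the least angle between $\gamma$ and a geodesic from $\gamma(t)$ to $z$.
\item[(F4)] Let $\xi$ be a direction at $y\in X$. The set of points of $\BX_{2R}(y)$ reached from $y$ by a geodesic whose angle $\vartheta$ with $\xi$ satisfies $|\cos\vartheta|\le\sigma$ has measure at most $C\sigma R^n$.
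\item[(F5)] Let $F$ be $L$-Lipschitz on an open set $U\subset X$ and $1$-convex, that is, $(F\circ\gamma)''\ge1$ along geodesics in $U$. Then $F$ has a downward gradient flow $\Phi_t$. It is a local semigroup, whose curves exist as long as they stay in a compact subset of $U$, have speed at most $L$, and do not increase $F$. As long as the geodesics joining the points involved lie in $U$,
\[
d(\Phi_ty,\Phi_tz)\le e^{-t}d(y,z),\qquad \frac{d}{dt}\,d(\Phi_ty,z)^2\le2\big(F(z)-F(\Phi_ty)\big)\quad\text{for a.e. }t .
\]
\end{itemize}

To see (F4), recall that the space of directions at $y$ has a distance non-decreasing map to $\Sf^{n-1}$ which preserves the distance from $\xi$, obtained by iterating logarithm maps. Combined with the logarithm at $y$, it sends our set into $\{w\in\R^n:|w|\le2R,\ |w_1|\le\sigma|w|\}$ by a map with $C$-Lipschitz inverse.

\section{The mollified energy and its monotonicity}

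As in \cite{HSV}, it is convenient to smooth out the normalized energy.

\begin{definition}
Let $\varphi(t)=(1-t)_+^2$. The \emph{mollified energy} and its \emph{pinching} are
\[
\theta(x,r):=r^{2-m}\int\varphi\Big(\frac{|z-x|^2}{r^2}\Big)|Du|^2\,dz,\qquad W(x,r):=\theta(x,16r)-\theta(x,r).
\]
\end{definition}

In this section all the balls involved are assumed to lie in $\Omega$. Clearly
\begin{equation}\label{eq_comp}
\theta(x,r)\le r^{2-m}\int_{B_r(x)}|Du|^2\le C(m)\,\theta(x,2r).
\end{equation}

\begin{lemma}\label{lem_mono}
If $u$ satisfies \eqref{eq_inner}, then $\theta(x,r)$ is non-decreasing in $r$. Moreover, with $C=C(m)$,
\begin{gather}
r^{-m}\int_{B_{4r}(x)}|D_{z-x}u|^2\,dz\le C\,W(x,r),\label{eq_rad}\\
|D_e\theta(\cdot,r)|(x)\le C r^{1-m}\Big(\int_{B_r(x)}|Du|^2\Big)^{1/2}\Big(\int_{B_r(x)}|D_eu|^2\Big)^{1/2},\label{eq_grad}\\
\int_a^bW(x,s)\,\frac{ds}s\le C\big(\theta(x,16b)-\theta(x,a)\big).\label{eq_tel}
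\end{gather}
\end{lemma}

\begin{proof}
Let $\phi(z)=\varphi(|z-x|^2/r^2)$. The choice $Y=\phi\,(z-x)$ in \eqref{eq_inner} gives
\[
r\,\partial_r\theta(x,r)=8r^{-m}\int\Big(1-\frac{|z-x|^2}{r^2}\Big)_+|D_{z-x}u|^2\,dz .
\]
This proves monotonicity, and \eqref{eq_rad} follows by integrating between $8r$ and $16r$. The choice $Y=\phi\,e$ gives $\int|Du|^2D_e\phi=2\int\pi(e,D\phi)$, and \eqref{eq_grad} follows from the Cauchy--Schwarz inequality. Finally, the left side of \eqref{eq_tel} equals $\int_b^{16b}\theta\,\frac{ds}s-\int_a^{16a}\theta\,\frac{ds}s$.
\end{proof}

In particular the \emph{density} $\Theta(x):=\lim_{r\to0}\theta(x,r)$ exists and is upper semicontinuous.

We say that $y_0,\dots,y_j$ \emph{$\rho$-effectively span} their affine hull if each $y_i$, $i\ge1$, is at distance at least $\rho$ from the affine hull of the preceding points. A set which contains no such $j+1$ points lies in the $\rho$-neighborhood of a $(j-1)$-plane. For $j=0$ this means that the set is empty.

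\begin{lemma}[cf.\ \cite{HSV}]\label{lem_span}
If $u$ satisfies \eqref{eq_inner} and $y_0,\dots,y_j\in B_r(x)$ $\rho r$-effectively span $L$, then
\[
r^{2-m}\int_{B_{3r}(x)}|D_Lu|^2\le C(m,\rho)\sum_{i=0}^jW(y_i,r).
\]
\end{lemma}

\begin{proof}
A unit vector parallel to $L$ is a combination of the vectors $(y_i-y_0)/r$ with coefficients bounded by $C(m,\rho)$. Write $y_i-y_0=(z-y_0)-(z-y_i)$ and use \eqref{eq_rad}.
\end{proof}

\section{Quantitative symmetry and energy concentration}\label{sec_sym}

\begin{assumption}\label{ass}
The space $X$ is $(A,s_0)$-admissible, the map $u\colon B_{100}\to X$ is energy minimizing, and $\int_{B_{100}}|Du|^2\le\Lambda$.
\end{assumption}

Under this assumption, constants may depend on $m,A,s_0,\Lambda$ without further mention, except that $C(m)$ depends on $m$ alone. By monotonicity, $\theta(x,r)\le C(m)\Lambda$ for $x\in B_{10}$ and $r\le90$. We set
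\[
\cS_{\e,r}:=\{x\in B_1:\theta(x,r)\ge\e\},\qquad\cS_\e:=\bigcap_{r>0}\cS_{\e,r}=\{x\in B_1:\Theta(x)\ge\e\}.
\]

\subsection{Main theorem on the concentration sets}

\begin{theorem}\label{th_main}
Under Assumption \ref{ass}, the following hold for every $\e>0$.
\begin{itemize}
\item[$(i)$] For $0<r\le R\le1/2$ and $x\in\R^m$, the set $\cS_{\e,r}\cap B_R(x)$ can be covered by $C(\e)(R/r)^{m-3}$ balls of radius $r$.
\item[$(ii)$] The set $\cS_\e$ is countably $(m-3)$-rectifiable.
\item[$(iii)$] For every $x\in B_1$ outside a set of Hausdorff dimension at most $m-3$, there is $\alpha>0$ such that $\theta(x,r)=O(r^\alpha)$ as $r\to0$.
\end{itemize}
\end{theorem}

The proof is given in Section \ref{sec_cov}. Note that Theorem \ref{th_lip}$(i)$ follows after rescaling small balls of $\Omega$. Indeed, if $\theta(x,r)=O(r^\alpha)$, then \eqref{eq_poinc} provides $p_j\in X$ with $\fint_{B_{2^{-j}}(x)}d(u,p_j)^2=O(2^{-j\alpha})$, and these points converge at the rate $2^{-j\alpha/2}$.

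\subsection{Higher integrability}
Apart from \eqref{eq_inner}, minimality enters Theorem \ref{th_main} only through the next lemma. The construction on skeleta is that of Schoen--Uhlenbeck and Luckhaus \cite{SU,Luc}, with the contraction $H$ in place of the nearest point projection.

\begin{lemma}\label{lem_hybrid}
Under Assumption \ref{ass}, for every $\lambda>0$, $p\in X$ and $B_{2r}(x)\subset B_{10}$,
\begin{equation}\label{eq_hybrid}
\int_{B_r(x)}|Du|^2\le\lambda\int_{B_{2r}(x)}|Du|^2+\frac{C(\lambda)}{r^2}\int_{B_{2r}(x)}d(u,p)^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $Q_t=(-t,t)^m$. By covering and scaling, it is enough to consider a minimizer on $Q_3$ with $E:=\int_{Q_3}|Du|^2\le C(m)\Lambda$, and to show that $\int_{Q_1}|Du|^2\le ChE+C(h)P$ for all small $h>0$, where $P:=\int_{Q_3}d(u,p)^2$. We may assume that $P$ is positive, and as small as we wish in terms of $h$, since otherwise the claim is trivial.

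Let $K_j$ be the part in $Q_3$ of the $j$-skeleton of the cubical grid with vertices $a+h\mathbb Z^m$. For a.e.\ $a\in[0,h)^m$, the restriction of $u$ to each cell is $W^{1,2}$, has gradient bounded by $|Du|$, and has as traces its restrictions to the faces. This follows from the scalar case, applied to $d(u,q)$ for $q$ in a countable dense set. By Fubini's theorem we can choose $a$ so that, in addition,
\[
\sum_{j=1}^{m-1}h^{m-j}\int_{K_j}|Du|^2\le CE,\qquad h^{m-1}\int_{K_1}d(u,p)^2\le CP .
\]
The cubes $a+Q_{ih}$, with $i$ an integer and $3/2\le ih\le5/2$, have disjoint boundaries. Hence one of them, say $Q$, satisfies
\[
\int_{K_j\cap\partial Q}|Du|^2\le Ch^{j+1-m}E\qquad\text{for }1\le j\le m-1 .
\]
On every edge $I$ we have $\sup_Id(u,p)^2\le h^{-1}\int_Id(u,p)^2+2\int_Id(u,p)|Du|$. Thus $u$ maps $K_1\cap\partial Q$ into $\BX_s(p)$, where $s^2=C(h)(P+\sqrt{PE})$. Since $P$ is small, $s\le s_0$. Let $H$ be the contraction of $\BX_s(p)$ given by Definition \ref{def_adm}, and let $o$ be its final value.

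We define $w\colon\partial Q\times[0,h]\to X$, equal to $u$ on $\partial Q\times\{0\}$ and to $o$ on $\partial Q\times\{h\}$. Over the edges we set $w(z,t)=H(u(z),t/h)$. If $I\subset\partial Q$ is a $j$-cell with $j\ge2$, then by induction $w$ is already defined on the boundary of the cube $I\times[0,h]$, and we extend it $0$-homogeneously from the center. Since $j+1\ge3$, the extension is $W^{1,2}$, and its energy is at most $Ch$ times the energy on the boundary. If $e_j$ denotes the total energy of $w$ over the $j$-cells, then
\[
e_1\le C\big(h^{3-m}E+h^{1-m}s^2\big),\qquad e_j\le Ch\big(e_{j-1}+h^{j+1-m}E\big).
\]
Therefore $e_{m-1}\le C(hE+s^2/h)\le ChE+C(h)P$. Transplant $w$ to an inner collar of $\partial Q$ by a uniformly bi-Lipschitz map, and extend it by $o$ to the rest of $Q$. This is a competitor for $u$ in $Q\supset Q_1$, and the claim follows.
\end{proof}

As in \cite{HKL}, inequalities \eqref{eq_hybrid} and \eqref{eq_poinc} combine into a reverse H\"older inequality. Gehring's lemma, in the form of \cite[Chapter V]{Gia}, then gives an exponent $q'>2$ such that $(\fint_{B_r(x)}|Du|^{q'})^{2/q'}\le C\fint_{B_{2r}(x)}|Du|^2$. By H\"older's inequality we obtain the following.

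\begin{corollary}\label{cor_nonconc}
Under Assumption \ref{ass}, there are $\gamma>0$ and $C$ such that, for $x\in B_1$, $r\le1$ and every measurable $G\subset B_r(x)$,
\[
r^{2-m}\int_G|Du|^2\le C\Big(\frac{\Vol(G)}{r^m}\Big)^{\gamma}\theta(x,4r).
\]
\end{corollary}

\subsection{Energy along planes of codimension two}
The next inequality says that an almost homogeneous minimizer has a definite fraction of its energy along \emph{every} $(m-2)$-plane.

\begin{proposition}\label{prop_key}
Under Assumption \ref{ass}, for $x\in B_1$, $r\le1$ and every $(m-2)$-dimensional subspace $V$,
\begin{equation}\label{eq_key}
\theta(x,r)\le C\,W(x,r)+C\,r^{2-m}\int_{B_{2r}(x)}|D_Vu|^2 .
\end{equation}
\end{proposition}

\begin{proof}
We rescale so that $x=0$ and $r=1$, and write points as $y+z$ with $y\in V$ and $z\in V^\perp$. Following \cite{HSV}, we test \eqref{eq_inner} with $Y=\psi(y)(1-|z|^2)_+\,z$, where the cut-off $\psi$ equals $1$ for $|y|\le1$ and $0$ for $|y|\ge3/2$. Since $\dim V^\perp=2$, the result is
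\[
\int_{\{|z|<1\}}\psi\,|z|^2|Du|^2=\int_{\{|z|<1\}}\Big[(1-|z|^2)\big(\psi|D_Vu|^2-\pi(z,D\psi)\big)+2\psi|D_zu|^2\Big].
\]
Here $D\psi\in V$ and $|D_zu|\le|D_{y+z}u|+|y||D_Vu|$. By \eqref{eq_rad},
\[
\int_{B_1}|z|^2|Du|^2\le C\,T,\qquad T:=W(0,1)+\int_{B_2}|D_Vu|^2 .
\]
We use this bound where $|z|\ge\sigma$, and Corollary \ref{cor_nonconc} where $|z|<\sigma$. Since $\theta(0,4)\le\theta(0,1)+W(0,1)$, we find
\[
\theta(0,1)\le C\sigma^{-2}T+C\sigma^{2\gamma}\big(\theta(0,1)+W(0,1)\big).
\]
It remains to fix $\sigma$ with $C\sigma^{2\gamma}\le1/2$.
\end{proof}

\section{Quantitative \texorpdfstring{$\e$}{epsilon}-regularity for Alexandrov targets}

In this section $X\in\Alex(n,v)$, and constants depend only on $m,n,v$.

\begin{theorem}\label{th_eps}
There are $\e_0,\alpha>0$ and $C$ such that, if $u\colon B_{8r}(x)\to X$ is energy minimizing and $\theta(x,8r)\le\e_0$, then
\[
d(u(y),u(z))^2\le C\,\theta(x,8r)\Big(\frac{|y-z|}r\Big)^{2\alpha}\qquad\text{for all }y,z\in B_r(x).
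\]
\end{theorem}

\subsection{Convex functions at every point and scale}
Producing strict concavity by averaging distance functions is an idea of Perelman \cite{Per}, and Kapovitch \cite{Kap} showed that the construction is stable under non-collapsed convergence. We need it with scale invariant bounds, so we give a direct proof.

\begin{proposition}\label{prop_convex}
There are $A\geq1$ and $s_0>0$, depending only on $n$ and $v$, with the following property. For all $p\in X$ and $0<s\le s_0$ there are a compact set $K\supset\BX_s(p)$, an $As$-Lipschitz function $F\colon K\to\R$, and a semigroup $\Phi_t\colon K\to K$, $t\geq 0$, such that
\begin{equation}\label{eq_two}
d(\Phi_ty,\Phi_{t'}y')^2\le e^{-2\min\{t,t'\}}\Big[d(y,y')^2-2(t-t')\big(F(y)-F(y')\big)+A^2s^2(t-t')^2\Big]
\end{equation}
for all $y,y'\in K$ and $t,t'\ge0$.
\end{proposition}

\begin{proof}
We will choose large constants $J$ and $N\geq 12$, and then $s_0$, in this order. Let $\nu(r)=r^{-n}\Ha^n(\BX_r(p))$ and $R_j=8sN^j$ for $0\le j\le J$. If $s_0$ is small, then $R_J\le1$, and by (F1) there is $j<J$ with $\nu(R_j)-\nu(R_{j+1})\le C/J$. Set $\rho=R_j/2\ge4s$ and $R=R_{j+1}=2N\rho$. For $z\in X$ put $b_z(y)=d(p,z)-d(y,z)$.

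\smallskip
\emph{Step 1: many points lie behind each point of a sphere.} The sphere $S=\{q:d(p,q)=\rho\}$ is not empty if $s_0$ is small, since then $\Ha^n(\BX_\rho(p))<v$. For $q\in S$ let
\[
Z_q:=\{z\in\BX_R(p):\ d(p,z)\ge R/4,\ \ b_z(q)\ge\rho/2\}.
\]
Consider the map $z\mapsto z_{1/N}$ of (F2), from $\BX_R(p)$ to $\BX_{2\rho}(p)$. If $z_{1/N}\in\BX_{\rho/4}(q)$, then $d(p,z_{1/N})\ge3\rho/4$. Hence $d(p,z)\ge3R/8$ and $d(q,z)\le\rho/4+d(p,z)-3\rho/4$, so that $z\in Z_q$. Thus (F2) gives
\[
\Ha^n(\BX_R(p)\setminus Z_q)\le(1+CR^2)N^n\big[\Ha^n(\BX_{2\rho}(p))-\Ha^n(\BX_{\rho/4}(q))\big].
\]
By (F1), $\Ha^n(\BX_{\rho/4}(q))\ge2c_1(2\rho)^n$ with $c_1=c_1(n,v)>0$. Dividing by $R^n$, we obtain
\begin{equation}\label{eq_Z}
R^{-n}\Ha^n(Z_q)\ge2c_1-C/J-CR^2\ge c_1,
\end{equation}
provided that $J=J(n,v)$ is large and $s_0$ is small.

\smallskip
\emph{Step 2: the convex function.} On $\BX_{3\rho}(p)$, where $|b_z|\le3\rho$, define
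\[
F_q(y):=\fint_{Z_q}\big(b_z(y)+4\rho\big)^2\,d\Ha^n(z).
\]
This function is $14\rho$-Lipschitz. A geodesic $\gamma$ in $\BX_{3\rho}(p)$ stays at distance at least $R/8$ from $Z_q$. Since $0<b_z+4\rho\le7\rho$, (F3) implies
\[
(F_q\circ\gamma)''\ge2\fint_{Z_q}|(b_z\circ\gamma)'|^2\,d\Ha^n(z)-\frac{C\rho}R
\]
in the sense of distributions. By (F3), (F4) and \eqref{eq_Z}, there is $\sigma=\sigma(n,v)>0$ such that, at each time, the right derivative of $b_z\circ\gamma$ has modulus larger than $\sigma$ for at least half of the points $z\in Z_q$, in measure. Choosing $N$ large, we get $(F_q\circ\gamma)''\ge\sigma^2-C/N\ge\sigma^2/2=:c_2$. Consequently
\[
F:=c_2^{-1}\sup_{q\in S}F_q
\]
is $1$-convex on $\BX_{3\rho}(p)$. It is $As$-Lipschitz with $A=A(n,v)$, because $\rho\le4N^Js$.

\smallskip
\emph{Step 3: the flow.} On $\BX_s(p)$ we have $b_z\le\rho/4$, so $c_2F\le(17\rho/4)^2$. For $q\in S$ we have $c_2F(q)\ge F_q(q)\ge(9\rho/2)^2$. Hence
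\[
K:=\{y\in\BX_\rho(p):c_2F(y)\le(17\rho/4)^2\}
\]
is compact, contains $\BX_s(p)$, and is invariant under the gradient flow $\Phi_t$ of $F$. Geodesics between points of $K$ lie in $\BX_{3\rho}(p)$, so (F5) applies. Since $F(\Phi_\tau y)\ge F(y)-A^2s^2\tau$, integration gives
\[
d(\Phi_hy,y')^2\le d(y,y')^2-2h\big(F(y)-F(y')\big)+A^2s^2h^2 .
\]
To prove \eqref{eq_two} we may assume $t\ge t'$. Take $h=t-t'$, and apply the $e^{-t'}$-Lipschitz map $\Phi_{t'}$ to both points.
\end{proof}

Gradient flows were used to build Lipschitz contractions of Alexandrov spaces in \cite{MY}. Here they give the following uniform statement.

\begin{corollary}\label{cor_adm}
Every $X\in\Alex(n,v)$ is $(A,s_0)$-admissible, with $A,s_0$ as above.
\end{corollary}

\begin{proof}
By \eqref{eq_two}, $\Phi_t$ is $e^{-t}$-Lipschitz and the curve $t\mapsto\Phi_ty$ has speed at most $Ase^{-t}$. So $H(y,t)=\Phi_{-\log(1-t)}(y)$ is $1$-Lipschitz in $y$ and $As$-Lipschitz in $t$, and it extends to $t=1$ by a constant.
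\end{proof}

\subsection{Outer variations}
Deforming a minimizer by a gradient flow, for a time which depends on the point, is a device used for other targets in \cite{Lav,LS}. Since $u$ is not known to stay in a small ball, we also need a cut-off in the target.

Fix $p$ and $s\le s_0$, and normalize $F(p)=0$. We extend $F|_{\BX_s(p)}$ to an $As$-Lipschitz function on $X$, still called $F$, with $|F|\le As^2$. Let $\chi\colon X\to[0,1]$ be $4/s$-Lipschitz, equal to $1$ on $\BX_{s/2}(p)$ and to $0$ outside $\BX_{3s/4}(p)$.

\begin{lemma}\label{lem_outer}
Let $u\colon\Omega\to X$ be energy minimizing, let $0\le\zeta\in C_c^\infty(\Omega)$, and set $\psi=\zeta\,\chi(u)$. Then
\begin{equation}\label{eq_outer}
\int\psi|Du|^2\le-\int D\psi\cdot D(F\circ u).
\end{equation}
\end{lemma}

\begin{proof}
For $t>0$, send $(x,y)\in\Omega\times X$ to $\Phi_{t\zeta(x)\chi(y)}(y)$ if $y\in\BX_s(p)$, and to $y$ otherwise. This map is Lipschitz by \eqref{eq_two}. Evaluating it at $(x,u(x))$ gives a competitor $u_t$. By \eqref{eq_two} and \eqref{eq_md}, a.e.\ on $\{u\in\BX_s(p)\}$ we have, for every $e$,
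\[
|D_eu_t|^2\le e^{-2t\psi}\Big[|D_eu|^2-2t\,D_e\psi\,D_e(F\circ u)+A^2s^2t^2|D_e\psi|^2\Big].
\]
The same holds a.e.\ on the complement, where $u_t=u$ and $\psi=0$. Sum over an orthonormal basis, integrate, use minimality, and let $t\downarrow0$ after dividing by $t$.
\end{proof}

\subsection{Decay of the energy}
We test \eqref{eq_outer} with a truncated Green function, as is classical for maps into convex balls \cite{GH}. The errors caused by $\chi$ are absorbed by Corollary \ref{cor_nonconc}.

\begin{proposition}\label{prop_decay}
There are $\e_1,\tau,\delta\in(0,1/2)$ such that, if $u\colon B_1\to X$ is energy minimizing and $\theta(0,1)\le\e_1$, then $\theta(0,\tau)\le(1-\delta)\theta(0,1)$.
\end{proposition}

\begin{proof}
We will choose large constants $N$ and $J$, and then $\delta$ and $\e_1$. Let
\[
\rho_j=2^{-8-j},\qquad U_j=B_{\rho_j}\setminus B_{\rho_{j+1}}\quad(0\le j\le J),\qquad\tau=\rho_{J+1}.
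\]
Write $\theta_0=\theta(0,1)$, and suppose that $\theta(0,\tau)>(1-\delta)\theta_0$. Below, $c$ and $C$ do not depend on $N,J,\delta,\e_1$.

By \eqref{eq_poinc} there is $p\in X$ such that $f=d(u,p)$ satisfies $\int_{B_{1/4}}f^2\le C\theta_0$. By \eqref{eq_rad}, $\int_{B_{1/4}}|z\cdot Df|^2\,dz\le C\delta\theta_0$. Hence the function $t\mapsto\|f(t\,\cdot)\|_{L^2(\Sf^{m-1})}$ is at most $C\sqrt{\theta_0}$ somewhere in $(1/8,1/4)$, and its oscillation on $(\tau,1/4)$ is at most $C(J)\sqrt{\delta\theta_0}$. If $\delta$ is small in terms of $J$, we conclude that
\[
\fint_{U_j}d(u,p)^2\le C\theta_0\qquad\text{for }0\le j\le J .
\]
Set $s=N\sqrt{\theta_0}$, which is at most $s_0$ if $\e_1\le s_0^2/N^2$, and let $G=\{d(u,p)\ge s/2\}$. By Corollary \ref{cor_adm}, the map $u(\cdot/200)$ satisfies Assumption \ref{ass} with $\Lambda=C(m)$. Chebyshev's inequality and Corollary \ref{cor_nonconc} then give
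\begin{equation}\label{eq_far}
\Vol(G\cap U_j)\le CN^{-2}\rho_j^m,\qquad\rho_j^{2-m}\int_{G\cap U_j}|Du|^2\le CN^{-2\gamma}\theta_0 .
\end{equation}

Let $\zeta$ be the function $|z|^{2-m}$, cut off smoothly inside $U_0$ and $U_J$. Then $\zeta+\rho_j|D\zeta|\le C\rho_j^{2-m}$ on $U_j$, and $\int|\Delta\zeta|\le C$. Since $\chi(u)=1$ outside $G$, Lemma \ref{lem_outer} yields
\[
\int\zeta|Du|^2\le\int(F\circ u)\,\Delta\zeta+C\int_G\zeta|Du|^2+Cs\int_G|D\zeta||Du| .
\]
The first term on the right is at most $Cs^2=CN^2\theta_0$. By \eqref{eq_far}, each annulus contributes at most $CN^{-2\gamma}\theta_0$ to the second term. By \eqref{eq_far} and Cauchy--Schwarz, it contributes at most $CsN^{-1-\gamma}\sqrt{\theta_0}=CN^{-\gamma}\theta_0$ to the third. Thus
\[
\int\zeta|Du|^2\le C\big(N^2+JN^{-\gamma}\big)\theta_0 .
\]

On the other hand, $\rho_j^{2-m}\int_{B_{\rho_j}}|Du|^2\ge\theta(0,\tau)\ge\theta_0/2$ for $j\le J$. By \eqref{eq_comp} we can fix $\ell=\ell(m)$ such that
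\[
\rho_j^{2-m}\int_{B_{\rho_{j+\ell}}}|Du|^2\le C(m)2^{-\ell(m-2)}\theta_0\le\theta_0/4 .
\]
So any $\ell$ consecutive annuli among $U_1,\dots,U_{J-1}$ contribute at least $\theta_0/4$ to $\int\zeta|Du|^2$. For large $J$ we arrive at
\[
cJ\le C\big(N^2+JN^{-\gamma}\big).
\]
This is false if we first choose $N$ with $CN^{-\gamma}\le c/2$, and then take $J$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_eps}]
For $y\in B_{3r}(x)$ we have $\theta(y,r)\le C\theta(x,8r)\le\e_1$, if $\e_0$ is small. Iterating Proposition \ref{prop_decay} gives $\theta(y,t)\le C(t/r)^{2\alpha}\theta(x,8r)$ for $t\le r$, where $\tau^{2\alpha}=1-\delta$. Now apply Morrey's lemma to the functions $d(u,q)$, with $q$ in a countable dense subset of $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_alex}, assuming Theorem \ref{th_main}]
Suppose that $u$ is continuous near $x$. Letting $r\to0$ in \eqref{eq_hybrid}, with $p=u(x)$, we get $\Theta(x)\le C(m)\lambda\,\Theta(x)$ for every $\lambda>0$, and so $\Theta(x)=0$. Conversely, if $\Theta(x)<\e_0$, then $u$ is $C^{0,\alpha}$ near $x$ by Theorem \ref{th_eps}. Hence
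\[
\sing(u)=\{\Theta>0\}=\{\Theta\ge\e_0\},
\]
and $u$ is locally $C^{0,\alpha}$ elsewhere. By Corollary \ref{cor_adm}, Theorem \ref{th_main} applies to the rescalings of $u$ on small balls. Part $(ii)$ gives rectifiability. Part $(i)$, used on $C(m)$ balls of radius $1/100$ covering $B_1$, gives \eqref{eq_mink}.
\end{proof}

\section{Reifenberg theorems and the best approximating plane}

Recall that $k=m-3$. For a finite measure $\mu$ on $\R^m$, the squared Jones number is
\[
D_\mu(x,r):=r^{-k-2}\min_L\int_{B_r(x)}\operatorname{dist}(y,L)^2\,d\mu(y),
\]
where $L$ ranges over affine $k$-planes. We quote two results, both of which are elementary when $k=0$.

\begin{theorem}[{\cite[Theorem 3.4]{NV17}}]\label{th_reif}
There are $\delta_R(m)>0$ and $C_R(m)$ with the following property. Let $\{B_{r_y}(y)\}_{y\in\cD}$ be finitely many disjoint balls with $y\in B_1$ and $r_y\le1$, and let $\mu=\sum r_y^k\delta_y$. If
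\[
\int_{B_t(x)}\int_0^tD_\mu(z,s)\,\frac{ds}s\,d\mu(z)\le\delta_R\,t^k\qquad\text{whenever }B_t(x)\subset B_2,
\]
then $\sum r_y^k\le C_R$.
\end{theorem}

\begin{theorem}[\cite{AT}]\label{th_AT}
Let $S\subset\R^m$ be a Borel set with $\Ha^k(S)<\infty$, and let $\mu$ be the restriction of $\Ha^k$ to $S$. If $\int_0^1D_\mu(x,s)\frac{ds}s<\infty$ for $\mu$-a.e.\ $x$, then $S$ is countably $k$-rectifiable.
\end{theorem}

The eigenvector computation below comes from \cite{NV17,HSV}. Thanks to Proposition \ref{prop_key}, no symmetry or pinching hypothesis is needed.

\begin{theorem}\label{th_best}
Under Assumption \ref{ass}, let $r\le1$ and let $\mu$ be a finite measure concentrated on $\cS_{\e,r}\cap B_r(x)$. Then
\[
D_\mu(x,r)\le\frac C{\e\,r^k}\int W(y,r)\,d\mu(y).
\]
\end{theorem}

\begin{proof}
We may assume that $\mu$ is a probability measure. Let $\bar y$ be its barycenter. Let $\lambda_1\ge\dots\ge\lambda_m$ be the eigenvalues of its covariance matrix, with orthonormal eigenvectors $e_j$. Then $\lambda_1\le r^2$ and $D_\mu(x,r)\le3r^{-k-2}\lambda_{m-2}$. For every $z$,
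\[
\lambda_je_j=\int\big((y-\bar y)\cdot e_j\big)(y-z)\,d\mu(y).
\]
Applying the seminorm $e\mapsto|D_eu|(z)$ and the Cauchy--Schwarz inequality, we get
\[
\lambda_j|D_{e_j}u|^2(z)\le\int|D_{z-y}u|^2(z)\,d\mu(y).
\]
Let $V$ be the span of $e_1,\dots,e_{m-2}$, and let $y'\in\cS_{\e,r}\cap B_r(x)$. For $y\in B_r(x)$ we have $B_{2r}(y')\subset B_{4r}(y)$, so \eqref{eq_rad} gives
\[
\lambda_{m-2}\,r^{2-m}\int_{B_{2r}(y')}|D_Vu|^2\le Cr^2\int W(y,r)\,d\mu(y).
\]
Multiplying \eqref{eq_key} at $y'$ by $\lambda_{m-2}$, we obtain
\[
\e\,\lambda_{m-2}\le Cr^2\,W(y',r)+Cr^2\int W(y,r)\,d\mu(y).
\]
Integration in $y'$ with respect to $\mu$ concludes the proof.
\end{proof}

\section{Proof of the main theorem by covering}\label{sec_cov}

We now prove Theorem \ref{th_main}, so Assumption \ref{ass} is in force and $\e>0$ is fixed. The scheme is that of \cite{NV17,NV18,HSV}. It rests on a packing estimate for pinched points and on a dichotomy.

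\subsection{The packing estimate}

\begin{lemma}\label{lem_pack}
There is $\eta=\eta(\e)>0$ with the following property. Let $R\le1/2$, and let $\{B_{r_y}(y)\}_{y\in\cD}$ be finitely many disjoint balls with centers in a ball of radius $R$. Suppose that $r_y\le R$, $y\in\cS_{\e,r_y}$ and $\theta(y,32R)-\theta(y,r_y)\le\eta$ for all $y\in\cD$. Then $\sum r_y^k\le C_R(m)R^k$.
\end{lemma}

\begin{proof}
Let $\mu_t=\sum_{r_y\le t}r_y^k\delta_y$. We show that $\mu_t(B_t(x))\le C_Rt^k$ for all $x$ and all $t=2^{-j}R$, $j\ge0$. This is trivial for small $t$, so assume that it holds at the scales $t/2,t/4,\dots$ Then
\begin{equation}\label{eq_rough}
\mu_s(B_{2s}(z))\le C(m)s^k\qquad\text{for all }z\text{ and all }s\le2t .
\end{equation}
Indeed, pick one of those scales $s'$ in $[s/4,s]$. The atoms with $r_y\le s'$ are controlled by the inductive assumption, and by disjointness there are at most $C(m)$ others.

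Let $\nu$ be the restriction of $\mu_t$ to $B_t(x)$, let $z$ be an atom of $\nu$, and let $s\le2t$. Then $D_\nu(z,s)=0$ unless $B_s(z)$ contains a second atom. In that case all the atoms in $B_s(z)$, including $z$, have radius at most $s$. So Theorem \ref{th_best} gives
\[
D_\nu(z,s)\le C(\e)\,s^{-k}\,\mathbf 1_{\{r_z\le s\}}\int_{B_s(z)}W(y,s)\,d\mu_s(y).
\]
For any ball $B_\sigma(x')$ with $\sigma\le2t$, Fubini's theorem, \eqref{eq_rough} and \eqref{eq_tel} now imply
\[
\int_{B_\sigma(x')}\int_0^\sigma D_\nu(z,s)\,\frac{ds}s\,d\nu(z)\le C(\e)\int_{B_{2\sigma}(x')}\int_{r_y}^\sigma W(y,s)\,\frac{ds}s\,d\mu_\sigma(y)\le C(\e)\,\eta\,\sigma^k .
\]
If $C(\e)\eta\le\delta_R$, the rescaled Theorem \ref{th_reif} completes the induction.
\end{proof}

\subsection{The dichotomy}

\begin{lemma}\label{lem_dich}
Given $\eta>0$ and $0<\rho<1/160$, there are $\delta>0$ and $\sigma\in(0,\rho)$, depending also on $\e$, with the following property. Let $t\le1/2$, $x\in B_1$ and $T\subset\cS_{\e,\sigma t}\cap B_t(x)$, and suppose that $\theta(y,16t)\le E$ for all $y\in T$. Then one of the following holds:
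\begin{itemize}
\item[$(a)$] the set $T':=\{y\in T:\theta(y,32\rho t)>E-\delta\}$ lies in the $\rho t$-neighborhood of a $(k-1)$-plane;
\item[$(b)$] $\theta(y,32\rho t)\ge E-\eta$ for every $y\in T$.
\end{itemize}
\end{lemma}

\begin{proof}
Rescale so that $t=1$. If $(a)$ fails, there are $y_0,\dots,y_k\in T'$ which $\rho$-effectively span a $k$-plane $L$. Since $W(y_i,1)<\delta$, Lemma \ref{lem_span} and \eqref{eq_rad} give
\begin{equation}\label{eq_L}
\int_{B_3(x)}\big(|D_Lu|^2+|D_{z-y_0}u|^2\big)\,dz\le C(\rho)\delta .
\end{equation}
Let $y\in T$, let $y'$ be its projection onto $L$, and let $\tau\in(0,1)$. We claim that $|y-y'|<\tau$, provided that $\sigma$ and $\delta$ are small in terms of $\tau,\rho,\e$.

Suppose not, and let $V$ be the $(m-2)$-dimensional space generated by $y-y'$ and the directions of $L$. Writing $y-y'=(y-z)+(z-y_0)+(y_0-y')$, we deduce from \eqref{eq_L} that, for $s\le1$,
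\[
s^{2-m}\int_{B_{2s}(y)}|D_Vu|^2\le\tau^{-2}\big(Cs^2+C(\rho)\,\delta\,s^{2-m}\big).
\]
Among the radii $s=16^{-j}$ with $J<j\le2J$, there is one with $W(y,s)\le C/J$. If $\sigma\le16^{-2J}$, Proposition \ref{prop_key} at this radius gives
\[
\e\le\theta(y,s)\le C/J+C\tau^{-2}16^{-2J}+C(\rho,\tau,J)\,\delta .
\]
This is impossible for $J$ large and $\delta$ small, and the claim is proved.

By \eqref{eq_grad} and \eqref{eq_L}, the function $\theta(\cdot,32\rho)$ changes by at most $C(\rho)\sqrt\delta$ along the segment from $y_0$ to $y'$. By \eqref{eq_grad} again, it changes by at most $C(\rho)\tau$ from $y'$ to $y$. Hence $\theta(y,32\rho)\ge E-\delta-C(\rho)(\sqrt\delta+\tau)$. We obtain $(b)$ by choosing first $\tau$, and then $\sigma$ and $\delta$.
\end{proof}

\subsection{Proof of the Minkowski bound}
Fix $r\le1/2$, and let $\mathcal N(T)$ be the least number of balls of radius $r$ covering a set $T$. Define $M(E)$ as the supremum of $(r/R)^k\mathcal N(T)$ over all $R\in[r,1/2]$ and all sets $T\subset\cS_{\e,r}$ which lie in a ball of radius $R$ and satisfy $\theta(\cdot,32R)\le E$ on $T$. This number is finite, and it vanishes for $E<\e$. We will find $\delta>0$ and $C(\e)$, independent of $r$ and $E$, such that
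\begin{equation}\label{eq_rec}
M(E)\le\tfrac12M(E)+C(\e)\big(M(E-\delta)+1\big).
\end{equation}
Since $\theta\le C(m)\Lambda$, Theorem \ref{th_main}$(i)$ follows by iterating \eqref{eq_rec} a bounded number of times.

Take $\eta$ from Lemma \ref{lem_pack}. Let $\rho=\rho(m)$ be a small constant to be fixed below, and take $\delta,\sigma$ from Lemma \ref{lem_dich}. Consider $T$ and $R$ as in the definition of $M(E)$. We may assume that $R>5r$. For $y\in T$, let $r_y$ be the least $s\in[r,R/5]$ with $\theta(y,s)\ge E-\eta$, and let $r_y=R/5$ if there is no such $s$. Vitali's lemma gives a finite set $\cD\subset T$ such that the balls $B_{r_y}(y)$, $y\in\cD$, are disjoint and the balls $B_{5r_y}(y)$ cover $T$. At most $C(m)$ of them have $r_y=R/5$, and Lemma \ref{lem_pack} applies to the others. Therefore
\begin{equation}\label{eq_sum}
\sum_{y\in\cD}r_y^k\le C(m)R^k .
\end{equation}

Fix $y\in\cD$, and set $t=5r_y$ and $T_y=T\cap B_t(y)$. If $\sigma t<r$, then $r^k\mathcal N(T_y)\le C(\e)t^k$. Otherwise Lemma \ref{lem_dich} applies to $T_y$. Since $r\le32\rho t<r_y$, we have $\theta(y,32\rho t)<E-\eta$, so $(b)$ fails and $(a)$ holds. Thus $T_y'$ is covered by $C(m)\rho^{1-k}$ balls of radius $\rho t\geq r$. The rest of $T_y$ is covered by $C(m)\rho^{-m}$ such balls, and on it $\theta(\cdot,32\rho t)\le E-\delta$. In both cases,
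\[
r^k\mathcal N(T_y)\le t^k\big[C(m)\rho\,M(E)+C(m)\rho^{-3}M(E-\delta)+C(\e)\big].
\]
Summing over $\cD$, using \eqref{eq_sum} and choosing $\rho=\rho(m)$ small, we obtain \eqref{eq_rec}. \qed

\subsection{Proof of rectifiability}
Let $\mu$ be the restriction of $\Ha^k$ to $\cS_\e$. Letting $r\to0$ in part $(i)$, we see that $\mu(B_s(x))\le C(\e)s^k$ for all balls. By Theorem \ref{th_best}, Fubini's theorem and \eqref{eq_tel},
\[
\iint_0^1D_\mu(x,s)\,\frac{ds}s\,d\mu(x)\le C(\e)\iint_0^1W(y,s)\,\frac{ds}s\,d\mu(y)<\infty .
\]
Part $(ii)$ now follows from Theorem \ref{th_AT}. \qed

\subsection{Proof of the pointwise decay}
Since \eqref{eq_key} is linear, the counting argument of \cite{CN} can be run with \emph{relative} pinching. Fix $\kappa>0$, let $\rho\le1/16$ be small in terms of $m$ and $\kappa$, and set $r_j=\rho^j$. Call an index $j\ge1$ \emph{good} for $y\in B_1$ if $W(y,r_j)<\delta\,\theta(y,r_j)$, and \emph{bad} otherwise.

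If $\delta=\delta(\rho)$ is small, then in any ball of radius $r_j$ the points for which $j$ is good lie within $\rho r_j$ of a $k$-plane. Otherwise, $m-1$ of them would $\rho r_j$-effectively span an $(m-2)$-plane. At the point $y$ among these where $\theta(\cdot,r_j)$ is largest, Proposition \ref{prop_key} and Lemma \ref{lem_span} would give $0<\theta(y,r_j)\le C(\rho)\delta\,\theta(y,r_j)$, which is absurd.

Let $T_N=\{y\in B_1:\theta(y,r_N)\ge r_N^\alpha\}$. A bad index satisfies $\theta(y,r_{j-1})\ge(1+\delta)\theta(y,r_j)$. Hence, if $\alpha=\alpha(\kappa,\rho,\delta)>0$ is small and $N$ is large, each $y\in T_N$ has at most $\kappa N$ bad indices in $\{1,\dots,N\}$. Split $T_N$ into at most $2^N$ parts according to the set of bad indices, and cover each part scale by scale. The number of balls is multiplied by at most $C(m)\rho^{-k}$ at a good index, and by at most $C(m)\rho^{-m}$ at a bad one. If $2C(m)\le\rho^{-\kappa}$, then $T_N$ is covered by $C(\rho)\,r_N^{-k-4\kappa}$ balls of radius $r_N$.

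It follows that $\limsup_NT_N$ has Hausdorff dimension at most $k+4\kappa$. Outside this set, $\theta(y,r)=O(r^\alpha)$. Intersecting these sets over a sequence $\kappa\to0$ proves part $(iii)$. \qed

\section{Continuity in non-negatively curved spaces, and a counterexample}\label{sec_last}

\subsection{Targets with Euclidean volume growth}
The uniformity of Theorem \ref{th_eps} has the following consequence. For $X=\mathcal A_Q(\R^n)$ it reduces to Almgren's H\"older estimate \cite{Alm}.

\begin{theorem}
Let $X$ be a complete $n$-dimensional Alexandrov space of non-negative curvature, with $\Ha^n(\BX_R(p))\ge vR^n$ for all $p$ and $R$. Then every energy minimizing map $u\colon\Omega\to X$ is locally $C^{0,\alpha}$ in $\Omega$, with $\alpha=\alpha(m,n,v)$, and the estimate of Theorem \ref{th_eps} holds with no smallness assumption.
\end{theorem}

\begin{proof}
For every $\lambda>0$ the space $(X,\lambda d)$ belongs to $\Alex(n,v)$. Choose $\lambda$ with $\lambda^2\theta(x,8r)\le\e_0$ and apply Theorem \ref{th_eps}. Both sides of its conclusion scale by $\lambda^2$.
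\end{proof}

The volume assumption cannot be dropped, as the target $\Sf^2\times\R$ shows.

\subsection{A counterexample for Lipschitz targets}
We finally prove Theorem \ref{th_lip}$(ii)$. In particular, admissibility alone does not imply $\e$-regularity.

For $a_i\in\R^3$, the map $\phi_i(x)=(x-a_i)/|x-a_i|$ into $\Sf^2$ is minimizing on every bounded domain \cite{BCL}. Hence $x\mapsto(x,\e_1\phi_1,\e_2\phi_2,\dots)$ is minimizing into an infinite product. We will reproduce its pull-back metric in a finite dimensional space, and fill each small sphere with a ball that competitors gain nothing by entering.

\begin{proof}[Proof of Theorem \ref{th_lip}$(ii)$]
\emph{Step 1: the map.} Choose disjoint closed balls $\overline B_{r_i}(a_i)\subset B_1\subset\R^3$, of total volume less than $\min\{\eta,1\}$, whose union is dense in $B_1$. Every point of $B_1$ outside this union is a limit of centers $a_i$.

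Let $\beta$ be a smooth cut-off equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. For $0<\e_i\le r_i/8$ set
\[
\zeta_i(x)=\e_i\,\beta\Big(\frac{|x-a_i|}{r_i}\Big)\phi_i(x),\qquad h_i=\e_i^2\,\phi_i^*g_0-\zeta_i^*g_0,
\]
where $g_0$ is the Euclidean metric. The tensor $h_i$ vanishes on $B_{r_i/2}(a_i)$, is smooth on $\R^3$, and satisfies $|h_i|\le C(\e_i/r_i)^2$. We take the $\e_i$ so small that $\sum\sup|h_i|\le1/2$. Then $g=g_0+\sum h_i$ is a continuous Riemannian metric on $Q=[-2,2]^3$. By Nash's $C^1$ theorem \cite{Nash}, there is a $C^1$ isometric embedding $I$ of $(Q,g)$ into a Euclidean space. Define on $B_2$
\[
u_0:=\Big(I,\ \sum_i\zeta_i,\ 0\Big),\qquad 0\in\R^3 .
\]
This map belongs to $W^{1,2}$, has an essential discontinuity at each $a_i$, and satisfies
\begin{equation}\label{eq_u0}
|Du_0|^2=3+\sum_i\e_i^2|D\phi_i|^2 .
\end{equation}
Since $\sing(u_0)$ is closed, $\Vol(B_1\setminus\sing(u_0))<\eta$.

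\smallskip
\emph{Step 2: the target.} In $\overline B_{r_i}(a_i)$ write $y=a_i+t\omega$ with $|\omega|=1$. Let $\Psi\colon Q\to Q$ be given by $\Psi(y)=a_i+2(t-2\e_i)_+\,\omega$ for $t\le4\e_i$, and by the identity outside the balls $B_{4\e_i}(a_i)$. This map is Lipschitz, and collapses $\overline B_{2\e_i}(a_i)$ to $a_i$. For an absolute constant $L$ to be chosen, define $G_i\colon Q\to\R^3\times\R^3$ by
\[
G_i(y)=\begin{cases}(t\omega,\ Lt\omega)&\text{if }t\le\e_i,\\(\e_i\omega,\ L(2\e_i-t)\omega)&\text{if }\e_i\le t\le2\e_i,\\(\zeta_i(\Psi(y)),\ 0)&\text{if }|y-a_i|>2\e_i .\end{cases}
\]
These maps are uniformly Lipschitz and have disjoint supports. So $G=(G',G'')=\sum G_i$ is Lipschitz, and so is $\Gamma:=(I\circ\Psi,G)$. Note that $u_0=\Gamma\circ\Psi^{-1}$ away from the points $a_i$.

We claim that $\Gamma$ is bi-Lipschitz. Checking each range of $t$, one finds
\[
y=\Psi(y)+\kappa(\Psi(y))\,G'(y)-L^{-1}G''(y),\qquad\kappa(x):=\sum_i\Big(2-\frac{|x-a_i|}{2\e_i}\Big)_+ .
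\]
Let $y,z\in Q$ with $\kappa(\Psi(y))\ge\kappa(\Psi(z))$. If $\kappa(\Psi(y))>0$, then $y\in B_{4\e_i}(a_i)$ for some $i$. In that case $|G'(y)|\le\e_i$ and $\kappa(\Psi(y))-\kappa(\Psi(z))\le|\Psi(y)-\Psi(z)|/(2\e_i)$. Since $0\le\kappa\le2$, in all cases
\[
|y-z|\le C\big(|\Psi(y)-\Psi(z)|+|G(y)-G(z)|\big).
\]
As $I$ is bi-Lipschitz, the claim follows. We let
\[
X:=(\Gamma\times\mathrm{id})\big(\partial(Q\times[0,1])\big),\qquad u:=(u_0,0).
\]
Then $X$ is a bi-Lipschitz image of $\Sf^3$, and $u$ takes values in $X$.

\smallskip
\emph{Step 3: minimality.} Discarding the last coordinate does not increase the energy. So it suffices to compare $u_0$ with maps $\Gamma\circ w$, where $w\in W^{1,2}(B_2,Q)$ is the identity near $\partial B_2$. Put $f=\Psi\circ w$. Since the $G_i$ have disjoint supports,
\begin{equation}\label{eq_split}
|D(\Gamma\circ w)|^2=|Df|^2+\sum_ie_i,\qquad e_i:=\operatorname{tr}(f^*h_i)+|D(G_i\circ w)|^2 .
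\end{equation}
For each $i$, define $\omega_i\colon B_2\to\Sf^2$ by
\[
\omega_i=\begin{cases}\phi_i\circ f&\text{where }|w-a_i|>2\e_i,\\\phi_i\circ w&\text{where }\e_i\le|w-a_i|\le2\e_i,\\P_b\big((w-a_i)/\e_i\big)&\text{where }|w-a_i|<\e_i .\end{cases}
\]
Here $b\in B_{1/2}$, and $P_b$ is the projection of the unit ball onto its boundary along rays from $b$. The three formulas match on the interfaces. Since $|DP_b(y)|\le C/|y-b|$ is square integrable in $b$, the averaging argument of Hardt and Lin \cite{HL87} gives a point $b$ for which $\omega_i\in W^{1,2}$ and
\[
\e_i^2\int_{\{|w-a_i|<\e_i\}}|D\omega_i|^2\le C_0\int_{\{|w-a_i|<\e_i\}}|Dw|^2,
\]
with an absolute constant $C_0$. We fix $L=\sqrt{C_0}$.

In the first region, $e_i=\e_i^2|D\omega_i|^2$ by the definition of $h_i$. In the other two, $f=a_i$ and so $f^*h_i=0$. Thus $e_i\ge\e_i^2|D\omega_i|^2$ in the second region, and $e_i\ge L^2|Dw|^2$ in the third. Since $\omega_i=\phi_i$ near $\partial B_2$, the minimality of $\phi_i$ gives
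\[
\int_{B_2}e_i\ge\e_i^2\int_{B_2}|D\omega_i|^2\ge\e_i^2\int_{B_2}|D\phi_i|^2 .
\]
Moreover $\int_{B_2}|Df|^2\ge3\Vol(B_2)$, because $f$ is the identity near $\partial B_2$. By \eqref{eq_split} and \eqref{eq_u0}, the energy of $\Gamma\circ w$ is at least that of $u_0$. Hence $u$ is energy minimizing in $B_2$, and therefore in $B_1$.
\end{proof}

\end{document}
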